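# Complete classification of vector rogue waves in the $n$-component nonlinear Schrödinger model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all rogue waves of the focusing $n$-component nonlinear Schrödinger ($n$-NLS) system, for every $n$ and every plane-wave background. A solution that approaches the background in the $(x,t)$ plane, together with its $x$-derivative, at an algebraic rate $\alpha>1/2$ is shown to be rational. All rational solutions that approach the background in this way, at any rate, are then listed without repetition. They are labelled by one core partition for each long-wave branch point of the modulation instability. As consequences, we find all parity-time ($\mathcal{PT}$) symmetric rogue waves, bound their amplitudes, and show that the integral of the squared intensity deviation is quantized.

*Introduction.*—Rogue waves (RWs) are large excitations confined in both space and time. Their prototype, the Peregrine soliton of the focusing NLS equation [1], has been produced in optical fibers and water tanks [2], and it is the first member of a hierarchy of rational solutions [3]. Systems with several components are richer, because the background has several branches of modulation instability (MI) and each branch supports its own RWs [4].

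Zhang, Ling, Yan and Konotop [5] found, for every $n$, a background on which all $n$ branches merge. On it they built a family of rational RWs with $\mathcal{PT}$-symmetric members. The family was extended to higher order in [6] and to block determinants in [7], whose patterns are analyzed in [7,8].

These are existence results. They do not say whether the lists are complete, or whether a RW must be rational at all. To our knowledge this has not been settled even for $n=1$. The closest result concerns another equation. Using the robust scattering transform of [9], Liu, Wei and Yang [10] proved that algebraically decaying solutions of the elliptic Boussinesq equation are rational, and found the degrees of their tau functions without listing the solutions. Their first step improves the decay by ellipticity, which the NLS equation lacks.

In this paper we prove that RWs of the $n$-NLS system are rational and classify them. The proofs are in the Supplemental Material, Secs. A–F.

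*The $n$-NLS model and classification of vector RWs.*—We consider
$$i\mathbf q_t+\tfrac12\mathbf q_{xx}+|\mathbf q|^2\mathbf q=0,\qquad \mathbf q=(q_1,\dots,q_n)^T ,$$
on a background with amplitudes $a_j>0$ and distinct real wave numbers $k_j$. After removing the common phase $e^{i|\mathbf a|^2t}$, the system becomes
$$(i\partial_t+\tfrac12\partial_x^2+U)\mathbf q=0,\qquad U=|\mathbf q|^2-|\mathbf a|^2. \tag{1}$$
Put $\theta(z)=zx-z^2t/2$ and $e_z=e^{i\theta(z)}$, so that the background is $q_{0j}=a_je_{k_j}$. We measure the deviation from it by
$$w_j=q_j/e_{k_j},\qquad \nu=|\mathbf w-\mathbf a|+|\mathbf w_x|,\qquad r=(1+x^2+t^2)^{1/2}.$$

The background is encoded in the rational function
$$R(z)=z-\sum_{j=1}^n\frac{a_j^2}{z-k_j}.$$
A disturbance with wave number $\kappa$ and phase velocity $c$ obeys $R(c+\kappa/2)=R(c-\kappa/2)$. The long-wave limits of the MI branches are therefore the critical points of $R$, none of which is real. Let $Z$ be the set of critical points, $Z_+$ its part in the upper half-plane, and $m_\zeta$ the order of the zero of $R-R(\zeta)$ at $\zeta$. Then $m_\zeta-1$ branches merge at $\zeta$, and $\sum_{Z_+}(m_\zeta-1)=n$.

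Every pattern of degeneracy occurs. By Heins's theorem [11], any $n$ points of the disc, counted with multiplicity, are the critical points of a Blaschke product of degree $n+1$, which is unique up to a disc automorphism. Passing to the half-plane and normalizing to $z+O(1/z)$ gives exactly one $R$ with prescribed critical points.

For $\zeta\in Z_+$, let $\mathcal F_\zeta$ be the span of the functions $\partial_z^le_z|_{z=\zeta}$, $l\ge0$. The *order* of an element is its highest $l$. Each $f\in\mathcal F_\zeta$ acts on germs at $\zeta$ by $\langle\partial_z^le_z|_\zeta,h\rangle=h^{(l)}(\zeta)$. Define $\hat R=R(-i\partial_x)$ by $\langle\hat Rf,h\rangle=\langle f,Rh\rangle$.

A finite-dimensional space $W=\bigoplus W_\zeta$, with $W_\zeta\subset\mathcal F_\zeta$, is *admissible* if $\hat RW\subset W$ and $e_\zeta\notin W$ for every $\zeta$. Write a basis as a row $f$, and let $N_\zeta=\dim W_\zeta$. Set
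$$I[h]=\int_x^\infty f^\dagger h\,dx',\qquad \Gamma=I[f],\qquad \psi_W(z)=e_z-f\,\Gamma^{-1}I[e_z],$$
$$q_{W,j}=a_j\frac{\psi_W(k_j)}{B(k_j)},\qquad B(z)=\prod_{\zeta\in Z_+}\Big(\frac{z-\zeta}{z-\bar\zeta}\Big)^{N_\zeta}. \tag{2}$$
This is the binary Darboux formula [12] under the constrained-KP reduction [13]. The content of the following theorem is that it misses nothing.

**Theorem.** *Every admissible $W$ gives a solution $\mathbf q_W$ of (1). For a smooth solution $\mathbf q$ on $\mathbb R^2$, the following are equivalent:*

1. *$\nu\le Cr^{-\alpha}$ for some $\alpha>1/2$.*
2. *$\mathbf w$ is rational in $(x,t)$, and $\nu\to0$ as $r\to\infty$.*
3. *$\mathbf q=\mathbf q_W$ for an admissible $W$.*

*The space $W$ is unique, and $\nu=O(1/r)$.*

Under condition 1, the assumptions on $a_j$ and $k_j$ lose no generality. If wave numbers coincide or amplitudes vanish, a unitary rotation produces components with zero background. Their conserved $L^2$ norms tend to zero as $t\to\infty$, so they vanish.

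Admissible spaces are easy to list. Fix $\zeta$, write $m=m_\zeta$, and take a local coordinate $\epsilon$ with $R-R(\zeta)\propto\epsilon^m$. Then $\hat R-R(\zeta)$ maps $f_l=\partial_\epsilon^le_z|_{\epsilon=0}/l!$ to a fixed multiple of $f_{l-m}$, and to zero if $l<m$. The set $S$ of orders occurring in $W_\zeta$ therefore omits $0$ and is closed under subtraction of $m$:
$$S=\{\,i+hm:\ 1\le i<m,\ 0\le h<M_i\,\},\qquad M_i\ge0 .$$
By row reduction, $W_\zeta$ is generated under $\hat R$ by the elements
$$f_{l}+\sum_{l'<l,\ l'\notin S}c_{ll'}f_{l'},\qquad l=i+(M_i-1)m,\quad M_i>0. \tag{3}$$
The complex constants $c_{ll'}$ are unique and arbitrary. The set $S$ encodes an $m$-core partition of size
$$d_\zeta=\sum_{l\in S}l-\tfrac12N_\zeta(N_\zeta-1).$$
Partitions label families of KP-I lumps in a similar way [14].

*$\mathcal{PT}$-symmetric vector rogue waves.*—Suppose $a_{n+1-j}=a_j$ and $k_{n+1-j}=-k_j$, and let $(\mathcal{PT}\mathbf q)_j=\overline{q_{n+1-j}(x,-t)}$. The map $\mathcal Tf=\overline{f(x,-t)}$ sends $e_z$ to $e_{-\bar z}$. Since $R$ is now odd, $\mathcal T$ preserves admissibility, and (2) gives $\mathcal{PT}\mathbf q_W=\mathbf q_{\mathcal TW}$. By the uniqueness of $W$, *a RW is $\mathcal{PT}$-symmetric if and only if $\mathcal TW=W$.*

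Thus $W_{-\bar\zeta}$ must equal $\mathcal TW_\zeta$. For imaginary $\zeta$, take $\epsilon$ real on the imaginary axis. The condition then says that all constants in (3) are real.

*Examples of vector rational rogue waves.*—For $n=1$, $a_1=1$ and $k_1=0$, we have $\zeta=i$, $m=2$ and $S=\{1,3,\dots,2N-1\}$. The only RWs of the scalar equation are therefore the $N$th-order waves with $N$ complex parameters, and $d=N(N+1)/2$.

A generic background has $n$ simple critical points in $Z_+$. Its RWs are nonlinear superpositions of $n$ such hierarchies, and nothing else.

The background of [5] is $a_j=\csc\vartheta_j$, $k_j=\cot\vartheta_j$, with $\vartheta_j=\pi j/(n+1)$. Here $Z_+=\{i\}$, $m=n+1$ and $R(i)=i(n+1)$. The $(n,l)$ waves of [5] are the case $S=\{l\}$, $1\le l\le n$. The block determinants of [7] have general labels $(M_1,\dots,M_n)$, and the Theorem shows that no further types exist.

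*Strength and amplitude of vector RWs.*—Every RW satisfies
$$\iint_{\mathbb R^2}\big(|\mathbf q|^2-|\mathbf a|^2\big)^2dx\,dt=8\pi\sum_{\zeta\in Z_+}d_\zeta\operatorname{Im}\zeta . \tag{4}$$
For $n=1$ this is the triangular-number relation put forward in [15]. It follows that no nontrivial RW is weaker than $8\pi\min_{Z_+}\operatorname{Im}\zeta$.

With $M_\zeta=\max_iM_i$, every RW also satisfies
$$\Big(\sum_j|B(k_j)q_j-q_{0j}|^2\Big)^{1/2}\le\sum_{\zeta\in Z_+}M_\zeta\operatorname{Im}R(\zeta), \tag{5}$$
where $|B(k_j)|=1$. On the background of [5] this gives
$$\sum_j|q_j|\le\sum_ja_j+M\sqrt n\,(n+1),\qquad |q_j|\le a_j+M(n+1).$$
The peak values in Cases A and B of [5] (odd $n$ in Case B) attain these bounds. They are thus optimal among all RWs with $M=1$, whatever the size of the determinant. Maximal amplitudes of the iterated family were studied in [6].

*Conclusions.*—Localization in space and time forces a solution of the $n$-NLS system to be rational, and the degeneracies of the long-wave MI determine all such solutions. We have not decided whether nonrational solutions exist with decay exponent $\alpha\le1/2$. Defocusing and mixed interactions, for which $R$ can have real critical points, also remain open.

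## Supplemental Material

We write $p=(x,t)$ and $D_0=i\partial_t+\frac12\partial_x^2$. Conjugation by $e_z$ turns $D_0$ into $D_z=D_0+iz\partial_x$. If $\psi=e_ze^{\varphi}$ solves $(D_0+U)\psi=0$, then
$$D_z\varphi+\tfrac12\varphi_x^2+U=0. \tag{6}$$

### A. The explicit solutions

**The equation.** Put $c=f\Gamma^{-1}$ and $U_W=\partial_x^2\log\det\Gamma=-(cf^\dagger)_x$. If $D_0h=0$, then
$$I[h]_x=-f^\dagger h,\qquad I[h]_t=-\tfrac i2(f^\dagger h_x-f_x^\dagger h).$$
Hence $D_0(cI[h])=(D_0c)I[h]+U_Wh$. Taking $h=f$ gives $D_0c=-U_Wc$, and taking $h=e_z$ then gives $(D_0+U_W)\psi_W=0$.

Write $\hat Rf=fA$ and $I_j=I[e_{k_j}]$. We have
$$\Gamma A-A^\dagger\Gamma=i\Big(f^\dagger f+\sum_ja_j^2I_jI_j^\dagger\Big),\qquad fA=-if_x+i\sum_ja_j^2e_{k_j}I_j^\dagger. \tag{7}$$
For exponentials these follow from $\int_x^\infty\overline{e_{z'}}\,e_z=i\,\overline{e_{z'}}\,e_z/(z-\bar z')$, and the general case follows by differentiating in $z$ and $\bar z'$. Multiply the first identity by $c$ on the left and $c^\dagger$ on the right, and insert the second. This gives
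$$\sum_ja_j^2|e_{k_j}-cI_j|^2-|\mathbf a|^2=-2\operatorname{Re}(f_xc^\dagger)-(cf^\dagger)^2=U_W .$$
So $\mathbf q_W$ solves (1).

**Decay.** Take a basis $f_i\in\mathcal F_{\zeta_i}$ whose orders $l_i$ are distinct within each $W_\zeta$. By Cauchy's determinant formula, $\det\Gamma$ results from applying the functionals $f_i$ in $z_i$, and their conjugates in $\bar z_i'$, to a constant multiple of
$$\frac{\prod_{i<i'}(z_i-z_{i'})(\bar z_i'-\bar z'_{i'})}{\prod_{i,i'}(z_i-\bar z'_{i'})}\;e^{i\sum_i[\theta(z_i)-\theta(\bar z_i')]}.$$
The product $(\psi_W/e_z)\det\Gamma=\det(\Gamma-I[e_z]f/e_z)$ is obtained in the same way, with the extra factor $\prod_i(z-z_i)/(z-\bar z_i')$.

Put $z_i=\zeta_i+\epsilon_i$ and $X_\zeta=x-\zeta t$, so that $\theta(z_i)=\theta(\zeta_i)+\epsilon_iX_{\zeta_i}-\epsilon_i^2t/2$. At each $\zeta$, the Vandermonde factor absorbs all but $d_\zeta$ of the derivatives. The term of top degree is proportional to $X_\zeta^{d_\zeta}\prod_{i<i'}(l_i-l_{i'})$, which is nonzero. Thus $\det\Gamma/\prod|e_\zeta|^{2N_\zeta}$ is a positive polynomial with leading part $C\prod|X_\zeta|^{2d_\zeta}$.

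The extra factor equals
$$B(z)\Big[1-\sum_i\frac{\epsilon_i}{z-\zeta_i}+\sum_i\frac{\bar\epsilon_i'}{z-\bar\zeta_i}+O(\epsilon^2)\Big],$$
and multiplication by $\sum_{\zeta_i=\zeta}\epsilon_i$ acts as $-i\partial/\partial X_\zeta$. Since $|X_\zeta|\asymp r$ for large $r$,
$$\mu_W:=\frac{\psi_W}{Be_z}=1+i\sum_\zeta d_\zeta\Big[\frac1{(z-\zeta)X_\zeta}+\frac1{(z-\bar\zeta)\bar X_\zeta}\Big]+O(r^{-2}), \tag{8}$$
uniformly for $z$ away from $Z$. The expansion may be differentiated, and $U_W=O(r^{-2})$. So condition 3 implies conditions 1 and 2.

**Proof of (4).** Expand $\log\mu_W=\sum\varphi_lz^{-l}$ at $z=\infty$. Equation (6) gives $\varphi_{1,x}=iU$ and
$$\tfrac12U^2=i\varphi_{2,t}+i\varphi_{3,x}+\tfrac12\varphi_{2,xx}.$$
By (8), $\varphi_l=i\sum d_\zeta(\zeta^{l-1}/X_\zeta+\text{c.c.})+O(r^{-2})$. Green's formula on large circles yields
$$\tfrac12\iint U^2=\sum_\zeta d_\zeta\Big(\zeta\oint\frac{dX_\zeta}{X_\zeta}+\text{c.c.}\Big),$$
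and each contour integral equals $-2\pi i$.

**Proof of (5).** Let $\Xi$ have rows $f$ and $a_jI_j^\dagger$, and put $\mathcal S=\Xi\Gamma^{-1}\Xi^\dagger\ge0$. Then $\mathcal S_{0j}=q_{0j}-B(k_j)q_j$. By (7), $\|\mathcal S\|=\|2\operatorname{Im}\tilde A\|$, where $\tilde A=\Gamma^{1/2}A\Gamma^{-1/2}$ and $\operatorname{Im}\tilde A\ge0$.

In a suitable orthonormal basis, $\tilde A$ is block triangular, with $M_\zeta$ scalar diagonal blocks equal to $R(\zeta)$ for each $\zeta$. The norm of a nonnegative block matrix is at most the sum of the norms of its diagonal blocks. Hence $\|\mathcal S\|\le2\sum M_\zeta\operatorname{Im}R(\zeta)$. The off-diagonal part of a row of a nonnegative matrix $\mathcal S$ has norm at most $\|\mathcal S\|/2$, which proves (5).

**Recovering $W$.** For $h\in\bigoplus\mathcal F_\zeta$ we have $\langle h,\psi_W\rangle=h-cI[h]$. The squared distance from $h$ to $W$ in $L^2(x,\infty)$ has $x$-derivative $-|h-cI[h]|^2$ and vanishes at $x=+\infty$. Therefore
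$$W=\{h:\ \langle h,\psi_W(p,\cdot)\rangle=0\ \text{ for all }p\}. \tag{9}$$

### B. Flat projectors

From now on assume condition 1 or 2. In both cases $\nu\le Cr^{-\alpha}$ for some $0<\alpha<1$. Under condition 2 this holds because a semialgebraic function that tends to zero does so at a power rate.

The Lax pair is the flat connection $dY=\mathcal AY$, with $Y=(Y_0,Y')\in\mathbb C\oplus\mathbb C^n$ and
$$\mathcal A=iH\,dx+\Big[-\tfrac i2H^2+iU\Pi+\tfrac12\begin{pmatrix}0&-\mathbf w_x^T\\ \bar{\mathbf w}_x&0\end{pmatrix}\Big]dt,\qquad H=\begin{pmatrix}\lambda&\mathbf w^T\\ \bar{\mathbf w}&K\end{pmatrix}.$$
Here $K=\operatorname{diag}(k_j)$, $\Pi=\operatorname{diag}(1,0,\dots,0)$ and $\lambda=\sigma+i\eta$. We have $\mathcal A(\bar\lambda)^\dagger=-\mathcal A(\lambda)$ and $(D_0+U)Y_0=0$. The propagator $E(p,p';\lambda)$ is entire in $\lambda$. A matrix function $P$ is called *flat* if $dP=[\mathcal A,P]$.

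A superscript $0$ marks background quantities, so $\mathcal A-\mathcal A^0=O((1+|\lambda|)\nu)$. For each root $z$ of $R(z)=\lambda$, the vector $y(z)=(1,a_j/(z-k_j))^T$ satisfies
$$\mathcal A^0y=i\,d\theta(z)\,y,\qquad y^Ty=R'(z).$$

We use the roughness of exponential dichotomies [16] in the following form. Let a constant matrix $M$ have spectral projectors $P_b^0$ with $\|e^{sM}P_b^0\|\le C_0e^{L_bs+g|s|/8}$, where the real numbers $L_b$ are at least $g$ apart. If $\sup|V|\le cg$, the solutions of $y'=(M+V(s))y$ split into subspaces. The $b$th consists of the solutions whose exponential rates at both ends lie within $g/4$ of $L_b$. The corresponding projectors depend analytically on parameters and satisfy $|P_b-P_b^0|\le C\sup|V|/g$. The constants depend only on $C_0$ and the dimension.

**Lemma 1.** *Let $\lambda_0$ be nonreal, and let $z_b$ be the distinct roots of $R=\lambda_0$. For $\lambda$ near $\lambda_0$, let $P_b^0$ be the background projector for the roots close to $z_b$. There is a unique flat decomposition of the identity into projectors with $P_b=P_b^0+O(r^{-\alpha})$, and it is analytic in $\lambda$.*

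*Proof.* Consider the real linear forms $L_b=-\operatorname{Im}\theta(z_b)$ on the plane. We have
$$L_{b'}-L_b=\operatorname{Im}\big[(z_b-z_{b'})\big(x-\tfrac12(z_b+z_{b'})t\big)\big].$$
All roots lie in the same half-plane as $\lambda_0$, so
$$\|L_b-L_{b'}\|\ge c\,|z_b-z_{b'}|\,\frac{|\operatorname{Im}(z_b+z_{b'})|}{1+|z_b+z_{b'}|}>0. \tag{10}$$
Choose a direction $v$ for which the numbers $L_b(v)$ are distinct, and apply roughness on distant lines parallel to $v$. Transport between two parallel lines is bounded, so a flat section has the same rates on both. All these lines therefore define one flat decomposition. It satisfies the estimate outside any double cone around $\pm v$.

In particular, it tends to $P_b^0$ at both ends of a line in another such direction $v'$. Its $b$th range then has the rates that characterize the decomposition built from $v'$, so the two coincide. This gives the estimate in all directions, and also uniqueness. ∎

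By uniqueness, $P_b(\bar\lambda)=P_b(\lambda)^\dagger$, and the projector of a group of roots is the sum of the individual projectors.

For $\lambda$ outside fixed neighborhoods of the critical values, the background eigenbasis is uniformly well conditioned and $|z_b-z_{b'}|\ge c$. Moreover,
$$|\operatorname{Im}z_b|=\frac{|\eta|}{1+\sum_j a_j^2|z_b-k_j|^{-2}}\ge\frac{c|\eta|}{(1+|\lambda|)^2}.$$
For any $p$, some direction at an angle of at least $\pi/4$ to $\pm p$ has gaps comparable to the norms in (10). Hence
$$|P_b-P_b^0|\le C(1+|\lambda|)^4\,r^{-\alpha}/|\eta|\quad\text{whenever the right side is at most }c. \tag{11}$$

### C. Continuation across the real axis

**Lemma 2.** *Each $P_b$ extends analytically to a neighborhood of any real point $\sigma_*$, and $P_b-P_b^0=O(r^{-\alpha})$ uniformly there.*

*Proof.* In a small disc $\Delta$ centered at $\sigma_*$, the $n+1$ roots are simple and analytic, and they are real for real $\lambda$. The forms $\partial_\lambda\theta(z_b)=(x-z_bt)/R'(z_b)$ are distinct. Choose $v$ on which their values are distinct at $\sigma_*$. After relabelling, $L_0(v)>\dots>L_n(v)$ in the upper half-disc $\Delta_+$, with gaps at least $c\eta$.

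It suffices to show that $P_b$ is bounded uniformly in $p$ and $\lambda$, and that $P_b(\lambda)-P_b(\bar\lambda)\to0$ as $\eta\to0$. Morera's theorem then gives the extension. Boundedness and (11) give $|P_b-P_b^0|\le Cr^{-\alpha}/|\eta|$. On a circle $|\lambda-\sigma_*|=\delta$ we have $|(\lambda-\sigma_*)^2-\delta^2|=2\delta|\eta|$. Multiplying by this polynomial and using the maximum principle removes the factor $1/|\eta|$.

*Case A: $\mathbf w$ rational.* Choose $v$ so that $\mathcal A^0(v)$ also has simple spectrum at $\sigma_*$. On a distant line $\ell$ parallel to $v$, diagonalize $\mathcal A(v)$ pointwise. Its eigenvalues are analytic in $\lambda$ and imaginary for real $\lambda$. Their real parts therefore keep a fixed order along $\ell$ for each sign of $\eta$.

The remainder created by the change of basis has $L^1$ norm at most a constant times the total variation of $(\mathbf w,\mathbf w_x)$ on $\ell$. This is at most $C\sup_\ell\nu$, since real rational functions of bounded degree have boundedly many intervals of monotonicity.

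Now use Levinson's integral equation for the $b$th solution, integrating components of lower rate from $-\infty$ and the others from $+\infty$. Its kernel is bounded by $1$. We obtain $|P_b-P_b^0|\le C\sup_\ell\nu$, uniformly in $\eta\ne0$. Two choices of $v$ give the bound $Cr^{-\alpha}$ on the whole plane.

As $\eta\to0$, the propagators $E(p,p';\lambda)$ and $E(p,p';\bar\lambda)$ tend to the same unitary matrix. So the limiting jump at $p$ is $O(|p'|^{-\alpha})$ for every $p'$, and it vanishes.

*Case B: $\alpha>1/2$.* Fix $1\le k\le n$. Let $\Sigma=P_0+\dots+P_{k-1}$ and $Q=\bigwedge^k\Sigma$, a flat projector of rank one. Use the frame $y(z_b)/\sqrt{R'(z_b)}$, which is orthonormal for real $\lambda$.

The connection on $\bigwedge^k\mathbb C^{n+1}$ is then $\mathfrak B+N$, with $\mathfrak B$ constant and diagonal, $N=O(r^{-\alpha})$ and $N+N^\dagger=O(\eta r^{-\alpha})$. Let the index $1$ denote the dominant basis vector $\mathbf e_1$. On a line $\ell$ parallel to $v$, put
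$$\omega=\mathfrak B_{11}+N_{11},\qquad M=(\mathfrak B+N-\omega)(v),\qquad m_\ell=\int_\ell r^{-2\alpha}ds<\infty .$$

For fixed $\lambda\in\Delta_+$, a flat section $Y$ in the range of $Q$ satisfies
$$d\log Y_1-\omega=\sum_{J\ne1}N_{1J}Y_J/Y_1=O(r^{-2\alpha})\quad\text{for large } r. \tag{12}$$
So $y'=My$ has a solution $y_-=Qy_-$ tending to $\mathbf e_1$ at $-\infty$. Likewise, $y'=-yM$ has a row solution $y_+=y_+Q$ tending to $\mathbf e_1^T$ at $+\infty$. The constant
$$T_\ell=y_+y_-=\lim_{s\to+\infty}(y_-)_1$$
is analytic and nonzero in $\Delta_+$, and $Q=y_-y_+/T_\ell$.

Let $y_\perp$ be the part of $y$ orthogonal to $\mathbf e_1$. Since $M_{11}=0$,
$$\operatorname{Re}(y^\dagger My)\le-c\eta|y_\perp|^2+C\eta r^{-\alpha}|y||y_\perp|\le C\eta r^{-2\alpha}|y|^2 .$$
Hence $|y_\pm|\le e^{C\eta m_\ell}$, and the harmonic function $h_\ell=-\log|T_\ell|+2C\eta m_\ell$ satisfies
$$h_\ell(\lambda)\ge\log\|Q(p,\lambda)\|\ge0\qquad(p\in\ell). \tag{13}$$
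By (12), at a fixed $\lambda_1\in\Delta_+$ we have $h_\ell(\lambda_1)\to0$ as $\ell$ recedes to infinity.

Next compare two parallel lines. Apply Stokes's theorem to long rectangles between them. The short sides contribute nothing in the limit, by (12), so
$$\log|T_\ell|-\log|T_{\ell'}|=\pm\operatorname{Re}\iint_{\rm strip}d\omega .$$
Flatness gives $d\omega=\sum_{J\neq1}N_{1J}\wedge N_{J1}$. This form is analytic in $\Delta$, of size $O(r^{-2\alpha})$, and imaginary for real $\lambda$. Hence $|h_\ell-h_{\ell'}|\le C\eta$, where $C$ depends on the width of the strip.

The nonnegative harmonic functions $h_\ell$ therefore have the same Herglotz boundary measure on the diameter. Its mass on a compact subinterval is at most $Ch_{\ell'}(\lambda_1)$ for every $\ell'$, so the measure is zero. By reflection and the boundary Harnack inequality, $h_\ell\le C\eta\,h_\ell(\lambda_1)\le C\eta$ in a smaller half-disc, uniformly in $\ell$.

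The nonzero singular values of a projector are at least $1$. So (13) gives $\|\Sigma\|\le\|Q\|\le1+C\eta$. Finally,
$$\|\Sigma-\Sigma^\dagger\|^2=\|\Sigma\|^2-1=O(\eta).$$
This proves the boundedness and the vanishing of the jump. ∎

### D. The point $\lambda=\infty$

**Lemma 3.** *Each $P_b$ is analytic at $\lambda=\infty$, and $P_b-P_b^0=O(r^{-\alpha})$ uniformly near it.*

*Proof.* For large $\lambda$ the roots are $z_0\sim\lambda$ and $z_j=k_j-a_j^2/\lambda+O(\lambda^{-2})$. Transport from a point where (11) applies gives
$$\log\|P_b(p,\lambda)\|\le C_p|\lambda|^{2+4/\alpha}\big(1+|\eta|^{-1/\alpha}\big).$$
By the Levinson–Domar theorem [17], subharmonic functions on a square that are majorized by a fixed power of $1/|\eta|$ are uniformly bounded above on compact subsets. So $P_b$ has finite order at infinity. By the Phragmén–Lindelöf principle, it suffices to bound $P_b$ on each nonreal ray. The uniform estimate then follows from the maximum principle.

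On horizontal lines $H=\lambda\Pi+O(1)$, and roughness gives $P_0=\Pi+O(1/|\eta|)$ for large $|\eta|$. This settles $P_0$.

For large $\lambda$, uniformly in $p$, the kernel of $P_0$ is now a graph $Y_0=\beta Y'$, with $\beta$ analytic and vanishing at infinity. The $x$-equation gives $\beta=-\mathbf w^T/\lambda+O(\lambda^{-2})$. On this kernel $dY'=\mathcal A'Y'$, where
$$\mathcal A'=i(K+\bar{\mathbf w}\beta)\,dx+\Big[-\tfrac i2\big(K^2+\bar{\mathbf w}\mathbf w^T+(\lambda+K)\bar{\mathbf w}\beta\big)+\tfrac12\bar{\mathbf w}_x\beta\Big]dt .$$
This connection is analytic at infinity, where it equals $i\,d\theta(K)$. By the maximum principle, $\mathcal A'-\mathcal A'^0=O(r^{-\alpha}/|\lambda|)$.

On a nonreal ray, the gaps (10) between $z_1,\dots,z_n$ are at least $c/|\lambda|$. Roughness therefore bounds $P_1,\dots,P_n$ outside a disc in the $(x,t)$ plane that does not depend on $|\lambda|$. Since $\mathcal A'$ is bounded, transport bounds them inside the disc as well. ∎

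We now write $P(p,z)$ for the projector belonging to the root $z$ of $\lambda=R(z)$. It is analytic on the Riemann sphere minus $Z$.

### E. The eigenfunction is rational in $z$

**Lemma 4.** *There is a flat section $Y(p,z)$ in the range of $P$, with $Y/e_z\to y(z)$ as $r\to\infty$, such that $\psi=Y_0$ has the following properties for large $r$. The function $\mu=\psi/e_z$ is rational in $z$, equals $1$ at $z=\infty$, and has poles only in $Z$, of bounded order. Moreover, $q_j=a_j\psi(k_j)$.*

*Proof. Step 1: the phase.* Fix a small $\delta$. For a nonzero flat section $Y$ in the range of $P(z)$, put $d\varphi=d\log Y_0-i\,d\theta(z)$. For $r\ge\rho(\delta)$, this form is analytic in $z$ outside the discs of radius $\delta/2$ around $Z$, as we check in three regions.

- Away from $k_j$ and $\infty$, we have $Y/Y_0=y(z)+O(r^{-\alpha})$, and so $d\varphi=O(r^{-\alpha})$.
- Near $k_j$, both $Y'/Y_j$ and $\lambda Y_0/Y_j=\lambda\beta Y'/Y_j$ are analytic, and the latter is close to $-a_j$. Now use $d\log Y_0=d\log(\lambda Y_0/Y_j)+(\mathcal A'Y')_j/Y_j$.
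- Near $\infty$, the $x$-equation gives $Y'/Y_0=\bar{\mathbf w}/\lambda+O(\lambda^{-2})$. Hence $\varphi_x=iU/z+O(z^{-2})$, and $\varphi_t=O(1/z)$ by (6).

The period of $d\varphi$ around a large circle lies in $2\pi i\mathbb Z$, is continuous in $z$, and vanishes at $z=\infty$. So $\varphi$ is single-valued. Normalizing it at a base point, write $\varphi=\sum_{\zeta\in Z}\varphi^\zeta$, where $\varphi^\zeta$ is its principal part at $\zeta$.

*Step 2: improved decay.* Regard $\Phi=(\varphi^\zeta)$ as a function of $p$ with values in the Hilbert space of principal parts, with the $L^2$ norms of the circles $|z-\zeta|=\delta$. Let $\mathcal P_\zeta$ denote the projection onto principal parts. Applying it to (6) eliminates $U$:
$$D_\zeta\varphi^\zeta=-\mathcal P_\zeta\big[i(z-\zeta)\varphi_x^\zeta+\tfrac12\varphi_x^2\big].$$
Thus $\mathbf D\Phi=\mathcal M(p)\Phi_x$, where $\mathbf D=\bigoplus D_\zeta$ and $\|\mathcal M\|\le\delta+C_\delta r^{-\alpha}\le2\delta$ for large $r$.

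The symbol of $D_\zeta$ is $\mathfrak p=-\tau-\zeta\xi-\xi^2/2$. It vanishes only at the origin, and
$$|\mathfrak p|\ge|\operatorname{Im}\zeta|\,|\xi|,\qquad|\mathfrak p|\ge c\min(1,|(\xi,\tau)|).$$
So $i\xi/\mathfrak p$ is bounded, with gradient $O(1+|(\xi,\tau)|^{-1})$. The Gagliardo seminorm and Hardy's inequality show that it multiplies $H^s(\mathbb R^2)$ boundedly for $0\le s<1$, and duality covers $-1<s<0$. Equivalently, $\mathcal J=\partial_x\mathbf D^{-1}$ is bounded on $L^2_s=r^{-s}L^2$ for $|s|<1$, with a norm independent of $\delta$.

Multiply $\Phi$ by a cutoff that vanishes on a large disc, and call the result $\Psi$. Set $\mathcal M=0$ on that disc. Then $\mathbf D\Psi=\mathcal M\Psi_x+F$, with $F$ compactly supported, and $\Psi_x\in L^2_{s_0}$ for $s_0=-1+\alpha/2$.

A tempered solution of $\mathbf Dg=0$ is a polynomial, and $L^2_{s_0}$ contains no nonzero polynomial. Hence
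$$(1-\mathcal J\mathcal M)\Psi_x=\mathcal JF .$$
For small $\delta$, the operator $\mathcal J\mathcal M$ is a contraction on both $L^2_{s_0}$ and $L^2_{3/4}$. Therefore $\Psi_x$ and $\mathbf D\Psi$ belong to $L^2_{3/4}\subset L^{5/4}$. Since $iU$ is the sum of the residues of $\varphi_x$, we conclude that $U\in L^{5/4}\cap L^\infty$.

*Step 3: normalization.* For nonreal $z$, the operator $G_z=D_z^{-1}$ is convolution in $t$ with the Fourier multipliers $\mp i\,e^{-i(z\xi+\xi^2/2)t}$, restricted to $\xi t\operatorname{Im}z<0$. These have $L^2_x$ norm at most $1$. By van der Corput's lemma and direct integration, their kernels are bounded by
$$C\min\big(|t|^{-1/2},|t\operatorname{Im}z|^{-1}\big)\le C|t|^{-2/3}|\operatorname{Im}z|^{-1/3}.$$
Interpolation and the Hardy–Littlewood–Sobolev inequality in $t$ give
$$\|G_z\|_{L^{5/4}\to L^5}\le C|\operatorname{Im}z|^{-1/5}. \tag{14}$$
The bound extends to Hilbert-valued functions. Pairing with Schwartz functions shows that $G_z$ is analytic in $z$.

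Since $\Psi=O(r^{1-\alpha})$, the polynomial $\Psi-\mathbf D^{-1}(\mathbf D\Psi)$ is a constant. Subtract it from $\Phi$. Then $\Phi$ is Lipschitz and in $L^5$ for large $r$, so it tends to zero.

Normalize $Y$ by $Y_0=e_ze^\varphi$ and extend it to the plane by flatness. The condition $\mu\to1$ makes this normalization independent of $\delta$. Thus $\mu(p,z)$ is analytic at all nonreal $z\notin Z$, and $\mu-1\in L^5\cap L^\infty$.

*Step 4: the singularities are poles.* We use the integral equation of KP-I scattering theory [18]. The function $\mu-1+G_z(U\mu)$ is annihilated by $D_z$ and lies in $L^5$, so
$$\mu=1-G_z(U\mu). \tag{15}$$
Factor $U=V_1V_2$ with $|V_i|=|U|^{1/2}\in L^{10/3}$. For $g=V_2(\mu-1)\in L^2$, equation (15) becomes
$$(1+V_2G_zV_1)g=-V_2G_zU .$$

The operator $V_2G_zV_1$ is compact. Indeed, by (14) we may take the $V_i$ bounded with compact support. The multiplier $1/\mathfrak p$ is the sum of an integrable function, which gives a Hilbert–Schmidt operator, and a bounded function vanishing at infinity, which gives a compact one.

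By (14) the operator is also small for large $|\operatorname{Im}z|$. The analytic Fredholm theorem shows that the solution of (15) is unique outside a discrete set and meromorphic in each half-plane. So $\mu$ has poles of bounded order at $Z$. Together with Step 1, this makes $\mu$ rational in $z$ for large $r$.

*Step 5: the field.* By Step 1, $(z-k_j)Y'$ is analytic at $k_j$. Its value there solves $dY'=i\,d\theta(K)Y'$. By the maximum principle, this value divided by $e_{k_j}$ tends to $a_j\mathbf e_j$ as $r\to\infty$. So the value is $a_je_{k_j}\mathbf e_j$. Letting $z\to k_j$ in $Y_0=\beta Y'$ gives $\psi(k_j)=w_je_{k_j}/a_j=q_j/a_j$. ∎

### F. Identification of the solution

Work in a half-plane $\Omega=\{t>\rho\}$ where Lemma 4 applies, and write $h^*(z)=h(\bar z)^\dagger$. The product $Y^*Y$ does not depend on $p$, so it equals its limit $R'(z)$. Hence $P=YY^*/R'$.

For $\zeta\in Z$, the sum of $\psi(p,z)\psi^*(p',z)/R'(z)$ over the roots of $R(z)=\lambda$ near $\zeta$ is the $(0,0)$ entry of $E(p,p';\lambda)$ times the projector of that group of roots. By Lemma 1 it is analytic at $\lambda=R(\zeta)$. Integrating against $\lambda^l\,d\lambda$ around this point gives a local form of the KP bilinear identity:
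$$\operatorname*{Res}_{z=\zeta}\,R(z)^l\,\psi(p,z)\,\psi^*(p',z)=0\qquad(l\ge0). \tag{16}$$

For $\zeta\in Z_+$, let $N_\zeta\ge0$ be the largest pole order of $\psi(p,\cdot)$ at $\zeta$ for $p\in\Omega$. Form $B$ as in (2) and put $\tilde\psi=B\psi$. Since $B^*=1/B$, the identity (16) holds for $\tilde\psi$. The function $\tilde\psi/e_z$ is rational, equals $1$ at infinity, and has poles only at the points $\bar\zeta$.

For $g=\sum g^\zeta\in\bigoplus\mathcal F_\zeta$, put $J[g]=\int_x^\infty\bar g\,e_z$. The formula for exponentials in Sec. A shows two things. First, $g\mapsto J[g]/e_z$ is a bijection onto the rational functions that vanish at infinity and have poles only at the $\bar\zeta$, with order $l$ corresponding to a pole of order $l+1$. Second,
$$\operatorname*{Res}_{z=\bar\zeta}J[g]\,h^*=i\,\overline{\langle g^\zeta,h\rangle}.$$
We may therefore write $\tilde\psi(p,z)=e_z(p)-J[g_p](p,z)$, where the functions $g_p$ have bounded order. Identity (16) at $\bar\zeta$ then becomes
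$$\langle\hat R^{\,l}g_p^\zeta,\ \tilde\psi(p',\cdot)\rangle=0\qquad(p,p'\in\Omega,\ l\ge0).$$

Let $W$ be the span of all the functions $\hat R^{\,l}g_p^\zeta$. It is finite-dimensional, invariant under $\hat R$, and annihilates $\tilde\psi$. It does not contain $e_\zeta$, because $\tilde\psi(\cdot,\zeta)\not\equiv0$ by the choice of $N_\zeta$. So $W$ is admissible.

Written out, the annihilation property says that
$$h(x,t)=\int_x^\infty\overline{g_p(x',t)}\,h(x',t)\,dx'\qquad(h\in W,\ p=(x,t)\in\Omega).$$
Since $g_p\in W$, it is the reproducing kernel of $W$ in $L^2(x,\infty)$. That is, $\bar g_p=f(p)\Gamma(p)^{-1}f^\dagger$, and so $\tilde\psi=\psi_W$ on $\Omega$. Comparing limits as $r\to\infty$ with (8) gives $N_\zeta=\dim W_\zeta$. Lemma 4 now yields $\mathbf q=\mathbf q_W$ on $\Omega$.

Under condition 2, both envelopes are rational, so they agree everywhere. Under condition 1, the difference $\mathbf u=\mathbf q-\mathbf q_W$ lies in $H^1(\mathbb R)$, locally uniformly in $t$, and obeys $|\frac d{dt}\|\mathbf u\|_2^2|\le C\|\mathbf u\|_2^2$. So it vanishes for all $t$. This proves condition 3.

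It remains to prove that $W$ is unique. By (8), $\mu_W$ solves (15), whose solution is unique for large $|\operatorname{Im}z|$. Hence $\mathbf q_W$ determines $\mu_W$. Since $e_\zeta\notin W$, (9) shows that $\psi_W(\cdot,\zeta)\not\equiv0$, so $\dim W_\zeta$ is the exact pole order of $\mu_W$ at $\zeta$. This determines $B$, then $\psi_W$, and then $W$ by (9). ∎
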